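\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\nd}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The number of Neumann domains]{The number of Neumann domains on negatively curved surfaces}
\author{Claude}
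\date{Autonomous unpublished manuscript}

\begin{abstract}
The random wave model predicts that an eigenfunction of a chaotic surface with eigenvalue $\lambda$ has about $\lambda$ critical points and about $\lambda$ Neumann domains. We prove lower bounds with the predicted exponent.

For a generic negatively curved metric there are arbitrarily large $\Lambda$ such that every eigenfunction with $\Lambda^{\eps}\le\lambda\le\Lambda$ has at least $\lambda^{1-\eps}$ Neumann domains. On the modular surface, every Hecke--Maass cusp form of large eigenvalue has at least $\lambda^{1-\eps}$ critical points in any fixed disc. On an arbitrary closed negatively curved surface, the bound $\lambda^{1-\eps}$ holds for all eigenfunctions which exceed a fixed negative power of $\lambda$ on a set of area $\lambda^{-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Neumann domains}

Let $(M,g)$ be a smooth Riemannian surface, which is closed, connected and orientable unless we say otherwise. We write $\Delta$ for its Laplacian, $K$ for its curvature and $|E|$ for the area of $E\subset M$. Eigenfunctions are real, and $\{f_n\}_{n\ge0}$ is an orthonormal basis with
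\[
-\Delta f_n=\lambda_nf_n,\qquad 0=\lambda_0<\lambda_1\le\lambda_2\le\ldots.
\]
If $p$ is a critical point of a Morse function $f$, then $W^s(p)$ and $W^u(p)$ stand for its stable and unstable manifolds under the flow of $-\nabla f$.

\begin{defn}\cite{BF}
A \emph{Neumann domain} of a Morse function $f$ is a connected component of a non-empty set $W^s(p)\cap W^u(q)$, where $p$ is a local minimum and $q$ is a local maximum. The \emph{Neumann count} $\nd(f)$ is the number of Neumann domains.
\end{defn}

The stable manifolds of the minima are open and have dense union, and the same holds for the unstable manifolds of the maxima. So each extremum gives rise to at least one Neumann domain, and
\begin{equation}\label{eq:count}
\nd(f)\ge\tfrac12\,\#\{\text{local extrema of }f\}.
\end{equation}
For a generic metric all non-constant eigenfunctions are Morse \cite{Uh}. When this is not known we count critical points instead, allowing the value $\infty$.

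\subsection{The Neumann count}

An eigenfunction with eigenvalue $\lambda$ satisfies the Neumann boundary condition on each of its Neumann domains. Zelditch \cite{Ze} suggested that $\lambda$ might often be the first positive Neumann eigenvalue of the domain. This would have a strong consequence. If the position of $\lambda$ in these Neumann spectra were bounded, then Neumann bracketing and Weyl's law would give
\begin{equation}\label{eq:expected}
\nd(f)\ge c\lambda .
\end{equation}
The same order is predicted for chaotic surfaces by Berry's model \cite{Be}, since random waves have a positive density of extrema on the scale of the wavelength (see for instance \cite{CMW}).

Band and Fajman \cite{BF} showed that the spectral position is unbounded on the flat torus, and Band, Egger and Taylor \cite{BET} traced this to the lens-like domains of separable eigenfunctions. The bound \eqref{eq:expected} fails there too: $\cos(2\pi mx)\cos(2\pi y)$ has only $8m$ Neumann domains. It remains to ask whether \eqref{eq:expected} holds when the geodesic flow is chaotic. We refer to \cite{ABBE} for a survey of Neumann domains.

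This is a quantitative form of Yau's problem on the growth of the number of critical points \cite[Problem 76]{Ya}. Jakobson and Nadirashvili \cite{JN} found a torus on which that number is bounded along a subsequence, and they raised the question for generic metrics. Gu and Yau \cite{GY} recently proved that the number tends to infinity on every surface other than the torus, and for generic metrics. In the presence of a reflection symmetry, lower bounds also follow from counts of nodal domains \cite{GRS,JJ,JZ,Ki,Zn}. Those arguments count sign changes along a curve, and so they stop at order $\sqrt\lambda$. There is no general upper bound for smooth metrics \cite{BLS}.

\subsection{Eigenfunctions in negative curvature}

We obtain the exponent in \eqref{eq:expected} for two basic examples of quantum chaos.

\begin{thm}\label{thm:main}~
\begin{enumerate}
\item\label{it:generic} Let $M$ have genus at least two. In the $C^\infty$ topology there is a residual set of negatively curved metrics on $M$ with the following property. For every $\eps>0$ there are arbitrarily large $\Lambda$ such that every eigenfunction $f$ with eigenvalue $\lambda\in[\Lambda^\eps,\Lambda]$ satisfies
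\[
\nd(f)\ge\lambda^{1-\eps}.
\]
In particular, $\nd(f_n)\ge n^{1-o(1)}$ along a set of indices of upper density one.
\item\label{it:modular} Let $D$ be a non-empty open subset of $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$ and let $\eps>0$. Every Hecke--Maass cusp form with sufficiently large eigenvalue $\lambda$ has at least $\lambda^{1-\eps}$ critical points in $D$. If the form is Morse in $D$, it has at least $\lambda^{1-\eps}$ local extrema there.
\end{enumerate}
\end{thm}

For an arbitrary negatively curved metric we reduce the problem to a weak non-vanishing property.

\begin{thm}\label{thm:criterion}
Let $(M,g)$ be negatively curved. For all $A,\eps>0$ there is $\delta>0$ such that the following holds. Let $f$ be an eigenfunction with $\|f\|_2=1$ and sufficiently large eigenvalue $\lambda$, and suppose that
\begin{equation}\label{eq:nonvanishing}
\big|\{|f|\ge\lambda^{-A}\}\big|\ge\lambda^{-\delta}.
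\end{equation}
Then $f$ has at least $\lambda^{1-\eps}$ critical points. If $f$ is Morse, then $\nd(f)\ge\lambda^{1-\eps}$.
\end{thm}

\begin{rem}
The exponent $A$ is arbitrary, so \eqref{eq:nonvanishing} allows all but a polynomially small part of the mass of $f$ to concentrate. By H\"older's inequality, \eqref{eq:nonvanishing} follows from $\|f\|_1\ge\lambda^{-o(1)}$, and hence from $\|f\|_p\le\lambda^{o(1)}$ for a single $p>2$. On hyperbolic surfaces the last bound is conjectured even for $p=\infty$ \cite{IS}. The separable eigenfunctions above satisfy \eqref{eq:nonvanishing}, so the curvature assumption cannot be dropped.
\end{rem}

\begin{rem}
We do not prove \eqref{eq:nonvanishing} for all eigenfunctions of every negatively curved surface. We also do not remove the factor $\lambda^{-\eps}$, and we give no upper bound.
\end{rem}

The proofs rest on the observation that two waves which cross with comparable amplitudes create extrema at the density of the wavelength. An eigenfunction is a sum of beams along geodesics, whose amplitudes may differ by large powers of $\lambda$. We look for the highest amplitude at which the beams cover a substantial area, so that all stronger beams may be avoided. Negative curvature forces beams of this amplitude to cross. The main difficulty is that the crossings might be confined to a very small set. We exclude this above the width of a beam by the two-ends Furstenberg inequality, and below that width by refined decoupling. These two tools were combined by Wang and Wu \cite{WW1} in their work on the restriction problem. For generic metrics we show in addition that a very small random perturbation scatters a part of every eigenfunction over a large region of phase space.

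Section \ref{sec:count} bounds the number of extrema by the oscillation of an energy density, and Section \ref{sec:micro} collects the microlocal tools. In Section \ref{sec:crossing} we state two propositions and deduce Theorem \ref{thm:criterion} from them. They are proved in Section \ref{sec:props}. The two parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:generic} and \ref{sec:modular}. Appendix \ref{app} contains the incidence estimate for geodesics.

We write $N_sE$ for the $s$-neighborhood of a set $E$. Constants implied by $\lesssim$ may depend on the surface and on the fixed exponents. A constant $C$ which appears in an exponent depends on the surface only.

\section{Counting critical points by oscillation}\label{sec:count}

Given $h>0$ and a smooth real function $u$, put
\[
P=\tfrac12\big(u^2+h^2|\nabla u|^2\big),\qquad H=|u|+h|\nabla u|+h^2|\nabla^2u|.
\]
Then $2P\le H^2$ and $h|\nabla P|\le H^2$. For an eigenfunction we take $h=\lambda^{-1/2}$. The function $P$ is constant for a single plane wave, so its gradient detects interference.

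\begin{defn}
The function $u$ is \emph{$\eps$-oscillating on $Y\subset M$} if, for some $L>0$,
\[
\int_{Y\cap\{H<L\}}|h\nabla P|^2>h^\eps L^4 .
\]
When $Y=M$ we just say that $u$ is $\eps$-oscillating.
\end{defn}

The next bound comes from a weighted identity of Gu and Yau \cite[Section 2]{GY}. We recall its proof, since a local form will be needed as well.

\begin{prop}\label{prop:count}
Let $f$ be an $\eps$-oscillating eigenfunction with finitely many critical points, and let $N$ be the number of those with positive index. Then
\[
2\pi N\ge2\lambda^{1-\eps/2}-\int_M|K|.
\]
For a Morse function, $N$ is the number of local extrema.
\end{prop}

\begin{proof}
Off the critical set let $e=\nabla f/|\nabla f|$. The eigenvalue equation gives
\[
V:=\frac{\nabla P}{h^2|\nabla f|^2}=\frac{\nabla^2f\,\nabla f-(\Delta f)\nabla f}{|\nabla f|^2}=\nabla_ee-(\dv e)e .
\]
So $V$ is the connection form of $e$, turned through a right angle. It follows that $\dv V=K$, and that the flux of $V$ out of a small disc about a critical point $p$ tends to $-2\pi\ind(p)$. Therefore
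\begin{equation}\label{eq:index}
\int\nabla\psi\cdot V=2\pi\sum_p\ind(p)\psi(p)-\int\psi K
\end{equation}
for every Lipschitz $\psi$ which is constant near each critical point. The index of an isolated zero of a gradient field on a surface is at most one.

Take $\psi=F(P)$ with $F(0)=0$. Here $F'=2/L^2$ on $[0,L^2/2]$ with small intervals about the values $P(p)$ removed, and $F'=0$ elsewhere. Then $0\le\psi\le1$. We shrink the removed intervals and use $h^2|\nabla f|^2\le2P$ to get
\[
\frac2{L^4}\int_{\{2P\le L^2\}}|\nabla P|^2\le2\pi N+\int|K| .
\]
The left side exceeds $2h^{\eps-2}$.
\end{proof}

\section{Basic microlocal analysis on $SM$}\label{sec:micro}

We identify vectors with covectors. Let $\pi:SM\to M$ be the unit tangent bundle, with the Sasaki distance $d$ and the geodesic flow $\varphi_t$. A \emph{tube of radius $s$} is a set $\Theta(z,s)=\bigcup_{|t|\le1}\varphi_tB(z,s)$, where $z\in SM$.

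Fix a small $\kappa>0$ and put
\[
k=1/h,\qquad w=h^{1/2-\kappa},\qquad Q=\sqrt{-\Delta},\qquad \Pi_n=\mathbf 1_{[n,n+1)}(Q),\qquad U(t)=e^{it(Q-k)} .
\]
We use symbols supported in a fixed compact subset of $T^*M$, whose derivatives of order $j$ are $O(w^{-j})$. Their semiclassical quantizations $\Op(a)$ are bounded on $L^2$. Composition, the elliptic parametrix and Egorov's theorem for bounded times hold in this class, and respect supports up to errors $O(h^\infty)$; see \cite{Zw} and \cite[Section 3]{DG}.

Let $\psi_w$ be such a symbol, equal to one within distance $w/2$ of $SM$ and supported within distance $w$. Take a maximal $w$-separated set in $SM$. For each of its points $z$ take a symbol $0\le\chi_z\le1$ which equals one within $4w$ of $z$ and is supported within $5w$. The \emph{phase space measure} of a function $u$ is
\[
\mu=\sum_z\|\Op(\chi_z)u\|_2^2\,\delta_z .
\]
We work with approximate eigenfunctions, in the sense that
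\begin{equation}\label{eq:quasi}
\|u\|_2=1,\qquad\|\Pi_n(Q-k)u\|_2\le\sigma\quad\text{for all integers }n\ge0,
\end{equation}
where $\sigma\ge h^A$ for some fixed $A$. An eigenfunction with eigenvalue $k^2$ satisfies \eqref{eq:quasi} for every $\sigma$.

\begin{lem}\label{lem:micro}
Let $\|u\|_2=1$ and $E\subset SM$.
\begin{enumerate}
\item\label{it:upper} If $a$ is supported within $2w$ of $SM$, then $\|\Op(a)u\|_2^2\lesssim\mu(N_{5w}\supp a)+O(h^\infty)$.
\item\label{it:lower} If an operator $B$ of the above class is microlocally the identity on $N_{6w}E$, then $\mu(E)\lesssim\|Bu\|_2^2+O(h^\infty)$. In particular $\mu(SM)\lesssim1$.
\item\label{it:flow} Assume \eqref{eq:quasi}. For $|t|\le1$ we have
\begin{gather}
\|u-\Op(\psi_w)u\|_2^2\lesssim\sigma^2h^{1/2},\qquad\|U(t)u-u\|_2^2\lesssim\sigma^2|t|,\label{eq:shell}\\
\mu(E)\lesssim\mu(N_{Cw}\varphi_tE)+\sigma^2\big(|t|+h^{1/2}\big).\label{eq:short}
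\end{gather}
For $1\le T\le\log k$ and $|t|\le T$ we have
\begin{equation}\label{eq:long}
\mu(\varphi_{-t}E)\le e^{CT}\big(\mu(N_{we^{CT}}E)+\sigma^2\big).
\end{equation}
\item\label{it:local} Suppose that $(h^2\Delta+1)u=0$ in a neighborhood of fixed size of the geodesic segments which lead from $E$ to $\varphi_tE$. Then the last term of \eqref{eq:short} may be replaced by $O(h^\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $G_E=\sum_{z\in E}\Op(\chi_z)^*\Op(\chi_z)$ is non-negative and uniformly bounded, and $\mu(E)=\langle G_Eu,u\rangle$. For $E=N_{5w}\supp a$ it is elliptic on $\supp a$, so that $\|\Op(a)u\|_2\lesssim\|G_Eu\|_2+O(h^\infty)$. This gives \eqref{it:upper}. Part \eqref{it:lower} follows from $G_E=B^*G_EB+O(h^\infty)$.

For each $j$, ellipticity lets us write $1-\Op(\psi_w)$ as an operator of norm $O(w^{-j})$ times $(h^2\Delta+1)^j$, up to $O(h^\infty)$. Hence
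\begin{equation}\label{eq:onshell}
(1-\Op(\psi_w))\,\mathbf 1_{\{|Q-k|\le\sqrt k\}}=O(h^\infty),
\end{equation}
and likewise with the factors reversed. Both bounds in \eqref{eq:shell} now follow by summing \eqref{eq:quasi} over $n$, with the weights $(n-k)^{-2}$ for $|n-k|\ge\sqrt k-1$ and $\min(t^2,(n-k)^{-2})$ respectively.

To get \eqref{eq:short}, bound $\mu(E)$ by part \eqref{it:lower}, insert $\Op(\psi_w)$ and the propagator using \eqref{eq:shell}, and apply Egorov's theorem and part \eqref{it:upper}. For small $h$ the constants here are controlled by the suprema of the principal symbols, so they depend only on $M$. Iteration gives \eqref{eq:long}. Under the assumption of part \eqref{it:local}, both $(Q-k)u$ and $(1-\Op(\psi_w))u$ are microlocally $O(h^\infty)$ along the segments. Duhamel's formula then replaces \eqref{eq:shell}.
\end{proof}

We next split $\mu$ at a given intensity $\alpha>0$. The ratio of the mass of a tube to its radius is the quantity measured by the microlocal Kakeya--Nikodym norms of Blair and Sogge \cite{BlS}. Among the measures $\nu\le\mu/\alpha$ with
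\begin{equation}\label{eq:frostman}
\nu(\Theta(z,s))\le s\qquad\text{for all }z\in SM,\ s\ge w,
\end{equation}
choose one of largest total mass. Call it $\nu_\alpha$ and call its mass $\mm(\alpha)$. Clearly $\mm(\alpha)\lesssim1/\alpha$. Let $Z_\alpha$ be the set of atoms at which $\nu_\alpha<\mu/\alpha$.

\begin{lem}\label{lem:split}
We have $\mu(SM\setminus Z_\alpha)\le\alpha\,\mm(\alpha)$. The set $Z_\alpha$ is covered by tubes of radii $s_i\ge w$ with $\sum s_i\lesssim\mm(\alpha)$.
\end{lem}

\begin{proof}
The first claim holds because $\mu=\alpha\nu_\alpha$ off $Z_\alpha$. By maximality, each point of $Z_\alpha$ lies in a tube of some radius $s\ge w$ with $\nu_\alpha$-mass at least $s/2$. Select disjoint tubes from these greedily, in order of decreasing radius. The selected radii sum to at most $2\mm(\alpha)$. The tubes of radius at most $s$ which meet a given tube of radius $s$ are together covered by $O(1)$ tubes of radius $Cs$.
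\end{proof}

\section{Crossing beams and the proof of Theorem \ref{thm:criterion}}\label{sec:crossing}

Two unit vectors at a point are \emph{$\theta$-transversal} if their angle lies in $[\theta,\pi-\theta]$. Given a radius $r$, an angle $\theta$ and $\xi\in S_xM$, let
\begin{align*}
S(\xi)&=\{z\in SM:\ d(\pi z,x)\le2r,\ d(z,\xi)\le\theta/200\},\\
S^+(\xi)&=\{z\in SM:\ d(\pi z,x)\le3r,\ d(z,\xi)\le\theta/100\}.
\end{align*}

\begin{defn}
A point $x$ is \emph{$m$-broad} if there are $\theta$-transversal $\xi_1,\xi_2\in S_xM$ with $\mu(S^+(\xi_i))\ge mr^2$ for $i=1,2$.
\end{defn}

The following two propositions are proved in the next section. The first holds on any surface. It says that broad points produce oscillation, as long as no strong beam passes nearby.

\begin{prop}\label{prop:broad}
There is an absolute constant $C_0$ such that the following holds for $0<\kappa\le\eta\le1/C_0$ and small $h$. Let $u$ be real and satisfy \eqref{eq:quasi}, let $\alpha\ge\sigma^2$, and let
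\[
r\ge wh^{-\kappa},\qquad h^\eta\le\theta\le1,\qquad r\theta^{-2}h^{-\kappa}\le R\le h^{1/2-\eta}.
\]
Let $X$ be an $R$-separated set of at least $h^\eta R^{-2}$ points, all of them $\alpha h^{3\eta}$-broad. Assume that $(h^2\Delta+q)u=0$ on $N_{10R}X$ for a function $q$ with $|q-1|\le h$, and that
\begin{equation}\label{eq:nostrong}
\mu\{z:\ \pi\varphi_tz\in N_{10R}X\text{ for some }|t|\le1\}\le\alpha .
\end{equation}
Then $u$ is $C_0\eta$-oscillating on $N_RX$.
\end{prop}

The second is purely geometric, and it is here that curvature is used.

\begin{prop}\label{prop:cross}
Let $(M,g)$ be negatively curved. For every $\gamma\in(0,1)$ there is $\delta(\gamma)>0$ such that the following holds for small $r$. Let $\nu$ be a measure on $SM$ of mass at least $r^{\delta(\gamma)}$, which gives mass at most $s$ to each tube of radius $s\ge r$. Put
\[
\bar\nu=\int_{|t|\le\gamma\log(1/r)}(\varphi_t)_*\nu\ud t .
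\]
Then there are $\theta\in[r^\gamma,1]$ and an $r$-separated set of at least $r^{\gamma-2}$ points, each of which carries $\theta$-transversal vectors $\xi_1,\xi_2$ with $\bar\nu(S(\xi_i))\ge r^{2+\gamma}$.
\end{prop}

Fix a family $\mathcal T$ of $O(w^{-2})$ tubes of radius $w$ which covers $SM$, such that any tube of radius $w$ meets $O(1)$ of them. One may center the tubes at the points of nets in finitely many local cross-sections of the flow.

\begin{prop}\label{prop:dichotomy}
Let $(M,g)$ be negatively curved. For all $A,\eps>0$ there is $\delta>0$ such that the following holds for $\kappa=\delta/100$ and small $h$. Let $u$ be a real solution of $(h^2\Delta+q)u=0$ on $M$, where $|q-1|\le h$, and let \eqref{eq:quasi} hold with $h^A\le\sigma\le1$. Then $u$ is $\eps$-oscillating in each of the following cases.
\begin{enumerate}
\item\label{it:a} The set $\{|u|\ge\sigma/h\}$ has area at least $h^\delta$.
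\item\label{it:b} The complement of any union of at most $h^\delta w^{-2}$ tubes from $\mathcal T$ has $\mu$-mass at least $\sigma^2h^\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta=\min(\eps,1)/C_0$. With a large constant $C_1$ depending on $M$, define
\[
\beta_0=\eta/2,\qquad\gamma_j=\beta_j/C_1,\qquad\beta_{j+1}=\min\big(\beta_j,\delta(\gamma_j)/3\big),\qquad\delta=\beta_{\lceil2A/\eta\rceil}/100 .
\]
Let $\alpha_j=h^{(j-1)\eta}$, and let $J$ be the last index with $\alpha_J\ge\sigma^2h^{-\eta}$. Then $0\le J\le2A/\eta$ and $\alpha_J<\sigma^2h^{-2\eta}$. With the index $j$ we associate the radii $r=wh^{-\beta_j/8}$ and $R=wh^{-\beta_j/4}$.

It is enough to find $j\le J$ with $\mm(\alpha_j)\le h^{\beta_j}$, an angle $\theta\ge h^{\beta_j/20}$, and
\begin{equation}\label{eq:goal}
\text{an $R$-separated set of at least $h^{\beta_j/2}R^{-2}$ points which are $\alpha_jh^{3\eta}$-broad.}
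\end{equation}
Indeed, by Lemma \ref{lem:split} the $11R$-neighborhood of $\bigcup_{|t|\le1}\pi\varphi_tZ_{\alpha_j}$ has area
\[
\lesssim\sum_i(s_i+R)\lesssim(R/w)h^{\beta_j}=h^{3\beta_j/4}.
\]
So most of the points in \eqref{eq:goal} are more than $10R$ away from these geodesic segments. They form a set $X$ which satisfies \eqref{eq:nostrong} with $\alpha=\alpha_j$, and Proposition \ref{prop:broad} applies. Since $\mm(\alpha_0)\le h^{\beta_0}$, one of the following alternatives holds.

\smallskip
\emph{First alternative: for some $j<J$ we have $\mm(\alpha_j)\le h^{\beta_j}$ and $\mm(\alpha_{j+1})>h^{\beta_{j+1}}$.}
As $r\le h^{1/3}$, Proposition \ref{prop:cross} applies to $\nu=\nu_{\alpha_{j+1}}$ with $\gamma=\gamma_j$. By \eqref{eq:long} and the choice of $C_1$, every $E\subset SM$ satisfies
\[
\bar\nu(E)\le r^{-C\gamma}\big(\alpha_{j+1}^{-1}\,\mu(N_rE)+h^\eta\big).
\]
Suppose that $N$ of the points given by Proposition \ref{prop:cross} are not $\alpha_{j+1}h^\eta$-broad. At each of them choose $\xi_i$ with $\mu(S^+(\xi_i))<\alpha_{j+1}h^\eta r^2$, and let $E$ be the union of the corresponding sets $S(\xi_i)$. These sets have bounded overlap, so
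\[
Nr^{2+\gamma}\lesssim r^{-C\gamma}h^\eta(Nr^2+1).
\]
For $C_1$ large this forces $N\le r^{\gamma-2}/2$. The other points contain an $R$-separated subset of size $\gtrsim r^\gamma R^{-2}$, which gives \eqref{eq:goal}.

\smallskip
\emph{Second alternative: $\mm(\alpha_J)\le h^{\beta_J}$.}
The set $F=N_{Cw}\pi Z_{\alpha_J}$ has area $\lesssim h^{\beta_J}$. Lemma \ref{lem:micro},\eqref{it:upper} and \eqref{eq:shell} give $\int_{M\setminus F}u^2\lesssim\alpha_J$. So $\{|u|\ge\sigma/h\}$ has area $\lesssim h^{\beta_J}$, and case \eqref{it:a} cannot occur.

In case \eqref{it:b}, partition $SM$ into cells, one inside each tube of $\mathcal T$. After the $\lfloor h^\delta w^{-2}\rfloor$ heaviest cells are removed, mass $\sigma^2h^\delta$ remains. So each of the heaviest cells has mass at least $c\sigma^2h^\delta w^2$. Let $\nu\le\mu$ give exactly this mass to each of them and none to the others. Let $\tilde\nu$ be the average of $(\varphi_t)_*\nu$ over $|t|\le h^{3\delta}$. Then
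\[
\tilde\nu(SM)\gtrsim\sigma^2h^{2\delta},\qquad\tilde\nu(B(z,w))\lesssim\sigma^2h^{-2\delta}w^3\quad\text{for all }z.
\]
Let $G=\{z:\mu(B(z,Cw))\ge\sigma^2h^{3\delta}w^3\}$, with $C$ large. By \eqref{eq:short}, $\tilde\nu(SM\setminus G)\lesssim\sigma^2h^{3\delta}$. Hence $G$ contains $\gtrsim h^{4\delta}w^{-3}$ points which are $w$-separated. After $C$ is increased by one, $G$ has volume $\gtrsim h^{4\delta}$.

By Fubini's theorem, $G\cap S_xM$ has length $\gtrsim h^{4\delta}$ for all $x$ in a set of area $\gtrsim h^{4\delta}$. For such an $x$ let $\theta=h^{5\delta}$ and cut $S_xM$ into arcs of length about $\theta/400$. The arcs in which $G$ has density at least $ch^{4\delta}$ have total length $\gtrsim h^{4\delta}$, so two of them have $\theta$-transversal centers $\xi_1,\xi_2$. Each of the two contains $\gtrsim h^{9\delta}/w$ points of $G$ which are $w$-separated. Therefore
\[
\mu(S^+(\xi_i))\gtrsim\sigma^2h^{12\delta}w^2\gg\alpha_Jh^{3\eta}r^2 .
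\]
This gives \eqref{eq:goal} with $j=J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Apply case \eqref{it:a} of Proposition \ref{prop:dichotomy} with $h=\lambda^{-1/2}$, $q=1$ and $\sigma=h^{2A+1}$. Under \eqref{eq:nonvanishing} with a small $\delta$, it shows that $f$ is $\eps$-oscillating. If $f$ has infinitely many critical points there is nothing to prove. Otherwise we conclude by Proposition \ref{prop:count} and \eqref{eq:count}.
\end{proof}

\section{Proofs of Propositions \ref{prop:broad} and \ref{prop:cross}}\label{sec:props}

\subsection{Interference at a broad point}

We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}, in the variable coefficient form of Iosevich, Liu and Xi \cite{ILX}; see also \cite{GWX}. Consider
\[
\mathcal EF(x)=h^{-1/2}\int_\R e^{i\Phi(x,\omega)/h}b(x,\omega)F(\omega)\ud\omega,\qquad x\in\R^2,
\]
where $\Phi$ and $b$ are smooth, $b$ has small support, and $\partial_\omega\nabla_x\Phi$ and $\partial_\omega^2\nabla_x\Phi$ are linearly independent there. The standard wave packet decomposition $F=\sum F_{\mathsf T}$ satisfies $\sum\|F_{\mathsf T}\|_2^2\lesssim\|F\|_2^2$. Each $\mathsf T$ is the $w$-neighborhood of a curve of bounded length. The function $\mathcal EF_{\mathsf T}$ is $O(h^{-1/4}\|F_{\mathsf T}\|_2)$, and it is $O(h^\infty)\|F\|_2$ outside $\mathsf T$.

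Take $N$ packets with $\|F_{\mathsf T}\|_2^2\asymp a$, and a union $Y$ of $h^{1/2}$-squares, each meeting at most $m$ of the sets $\mathsf T$. Refined decoupling states that the sum of these packets satisfies
\begin{equation}\label{eq:decoupling}
\int_Y\Big|\sum\mathcal EF_{\mathsf T}\Big|^6\lesssim h^{-C\kappa}m^2\cdot Na^3h^{-1}+O(h^\infty)\|F\|_2^6 .
\end{equation}

Fix a Schwartz function $\chi$ with $\chi(0)=1$ and $|\chi|\ge1/2$ on $[-1,1]$, whose Fourier transform is supported in $[\eps_0/2,\eps_0]$ for a small $\eps_0$. With $X$ and $R$ as in Proposition \ref{prop:broad}, define a seminorm by
\[
\|v\|_X^2=\sum_{x\in X}R^2\Big(R^{-2}\int_{B(x,5R)}|v|^6\Big)^{1/3}.
\]

\begin{lem}\label{lem:mixed}
If $n\in[k/3,2k]$, then $\|\chi(Q-n)v\|_X\lesssim h^{-C\eta}\|v\|_2$, with an absolute $C$.
\end{lem}

\begin{proof}
Up to $O(n^{-\infty})$, the kernel of $\chi(Q-n)$ is $n^{1/2}e^{-ind(x,y)}b_n(x,y)$. Here $b_n$ is bounded in $C^\infty$ and supported where $d(x,y)\asymp\eps_0$ \cite[Lemma 5.1.3]{So1}. Localize $x$ to a small disc and write $y$ in geodesic polar coordinates $(s,\omega)$ about its center. For fixed $s$ and $x$, the vector $\nabla_xd(x,y)$ moves along the unit circle with non-zero speed as $\omega$ varies. By Minkowski's inequality in $s$, it is enough to prove the bound for an operator $\mathcal E$ as above.

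Sort the packets dyadically by $a$. For each class, sort the balls $B(x,6R)$ dyadically by the number $m$ of sets $\mathsf T$ which meet them. Apart from negligible terms there are $O(\log^2k)$ cases. Each $\mathsf T$ meets $O(1/R)$ balls, so the balls of one case have total area $\lesssim NR/m$. By H\"older's inequality and \eqref{eq:decoupling}, their contribution to $\|\sum\mathcal EF_{\mathsf T}\|_X^2$ is
\[
\lesssim(NR/m)^{2/3}\big(h^{-C\kappa}m^2Na^3h^{-1}\big)^{1/3}\le h^{-C\eta}Na\lesssim h^{-C\eta}\|F\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:broad}]
Divide $u$ by $\sqrt\alpha$. Now $\alpha=1$, $\sigma\le1$ and $\|u\|_2\le h^{-A}$. All constants in the exponents below are absolute, and $\eta$ is small compared with them.

\smallskip
\emph{Step 1: an $L^6$ bound.}
Let $a$ be a cutoff to the vectors whose geodesic meets $N_{9R}X$ within unit time, supported within $2w$ of $SM$. By \eqref{eq:onshell} and Egorov's theorem,
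\[
\chi(Q-k)u=\chi(Q-k)\Op(a)u+O(h^\infty)\qquad\text{on }N_{5R}X.
\]
Also $\|\Op(a)u\|_2\lesssim1$, by \eqref{eq:nostrong} and Lemma \ref{lem:micro},\eqref{it:upper}.

Let $\Psi$ be a smooth function of $hQ$, equal to one near $1$ and supported in $[1/2,3/2]$. Up to $O(h^\infty)$, the function $(\Psi-\chi(Q-k))u$ is the sum of its components in $\Ran\Pi_n$ with $k/3\le n\le2k$. By \eqref{eq:quasi}, each has the form $\chi(Q-n)v_n$ with $\|v_n\|_2\lesssim(1+|n-k|)^{-1}$. Lemma \ref{lem:mixed} thus gives $\|\Psi u\|_X\le h^{-C\eta}$. So for at least half of the points $x\in X$, the mean of $|\Psi u|^6$ over $B(x,5R)$ is at most $h^{-C\eta}$. We keep only these points.

We have $1-\Psi=B_0(h^2\Delta+1)$, where the pseudodifferential operator $B_0$ is bounded on $L^6$ and has kernel $O(h^\infty)$ at distance $\gtrsim R$ from the diagonal. For concentric balls $B'\subset B''\subset B(x,5R)$ whose radii differ by $\gtrsim R$, the equation gives
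\[
\|u\|_{L^6(B')}\lesssim\|\Psi u\|_{L^6(B')}+h\|u\|_{L^6(B'')}+O(h^\infty).
\]
We iterate this a bounded number of times and then use interior elliptic estimates on the scale $h$. The result is
\begin{equation}\label{eq:L6}
\int_{B(x,3R)}H^6\le h^{-C\eta}R^2 .
\end{equation}

\smallskip
\emph{Step 2: passage to the plane.}
Fix one of the remaining points $x$. Put $v_0(y)=u(\exp_x(hy))$, $r'=r/h$ and $R'=R/h$. On $|y|\le3R'$ we have $|(\Delta_{\R^2}+1)v_0|\lesssim R^2H$. We remove this error by convolution with the real fundamental solution of the Helmholtz equation, which decays like $|y|^{-1/2}$. By the Young and Calder\'on--Zygmund inequalities, the correction and its first two derivatives have $L^6$ means at most $R^2R'^{3/2}h^{-C\eta}\le h^{1/5}$.

The corrected function has an expansion $\sum c_nJ_n(|y|)e^{in\arg y}$ in $|y|<3R'$. For $|n|>2R'$, the function $|J_n|$ grows at least like the power $|n|/4$ on $[0,1.9R']$. So these terms are exponentially small on $|y|\le R'$. The other coefficients are polynomially bounded in $k$. We obtain a real wave
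\[
v(y)=EF(y):=\int_{S^1}e^{iy\cdot\omega}F(\omega)\ud\omega,\qquad\|F\|_2\le h^{-C},
\]
such that $v-v_0$ and its first two derivatives have $L^6$ means $\lesssim h^{1/5}$ on $|y|\le R'$.

Let $\xi_1,\xi_2$ be the directions in which $x$ is broad. Let $a_i$ be a cutoff on $\R^2$, equal to one within $\theta/20$ of $\xi_i$ and supported within $\theta/10$. Let $\phi$ be a cutoff equal to one on $|y|\le4r'$ and supported in $|y|\le5r'$. Apply Lemma \ref{lem:micro},\eqref{it:lower} to $\phi\,a_i(D_y)$, preceded by a cutoff to $|y|\le R'$. We may replace $v_0$ by $v$, at a cost $O(h^{1/5}R')$ in $L^2$. We may then drop the outer cutoff, since the kernel of $a_i(D_y)$ decays on the scale $1/\theta$. This gives
\begin{equation}\label{eq:Ni}
N_i:=\|\phi\,E(a_iF)\|_{L^2(\R^2)}\gtrsim h^{3\eta/2}r',\qquad i=1,2.
\end{equation}

\smallskip
\emph{Step 3: interference.}
As in Zygmund's $L^4$ estimate \cite{Zy}, we use that a non-zero sum of two unit vectors determines them up to order. Put $g_i=a_iE^*(\phi^2E(a_iF))$. Then $\langle F,g_i\rangle=N_i^2$, and the trace inequality $\|E^*\phi\|\lesssim\sqrt{r'}$ gives $\|g_i\|_2\lesssim\sqrt{r'}N_i$. The $j$-th derivative of $g_i$ is $O(h^{-C}r'^j)$.

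Let $e$ be the unit bisector of $\xi_1$ and $\xi_2$, and let $P_v=\frac12(v^2+|\nabla v|^2)$. Then
\[
\partial_eP_v(y)=\frac i2\iint p(\omega,\omega')e^{iy\cdot(\omega+\omega')}F(\omega)F(\omega')\ud\omega\ud\omega',\quad p=(1-\omega\cdot\omega')\,e\cdot(\omega+\omega').
\]
Let $I_i$ be the arc of radius $\theta/5$ about $\xi_i$. On $I_1\times I_2$ we have $p\gtrsim\theta^3$, and addition is a diffeomorphism with Jacobian between $c\theta$ and $1$. Define a Schwartz function $\Omega$ by
\[
\widehat\Omega(\omega+\omega')=\frac{g_1(\omega)g_2(\omega')}{p(\omega,\omega')},\qquad(\omega,\omega')\in I_1\times I_2,
\]
and $\widehat\Omega=0$ off $I_1+I_2$. Then
\[
|\langle\partial_eP_v,\Omega\rangle|=N_1^2N_2^2,\qquad\|\Omega\|_2\lesssim\theta^{-3}r'N_1N_2 .
\]
The $j$-th derivatives of $\widehat\Omega$ are $O(h^{-C}(r'/\theta^2)^j)$. As $R'\ge h^{-\kappa}r'/\theta^2$, the integral of $|\Omega|$ over $|y|>R'$ is $O(h^\infty)$. The Cauchy--Schwarz inequality and \eqref{eq:Ni} now give
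\[
\int_{|y|\le R'}|\nabla P_v|^2\gtrsim\theta^6\,\frac{N_1^2N_2^2}{r'^2}\gtrsim h^{12\eta}r'^2\ge h^{14\eta}R'^2 .
\]
The errors of Step 2 are far smaller than this. Hence
\begin{equation}\label{eq:interference}
\int_{B(x,R)}|h\nabla P|^2\ge h^{15\eta}R^2 .
\end{equation}

\smallskip
\emph{Step 4: truncation.}
By \eqref{eq:L6}, the set $\{H\ge L\}$ contributes at most $L^{-2}h^{-C\eta}R^2$ to \eqref{eq:interference}. We take $L^2=h^{-(C+16)\eta}$ and sum over the balls $B(x,R)$, which have bounded overlap. This yields
\[
\int_{N_RX\cap\{H<L\}}|h\nabla P|^2\gtrsim h^{16\eta},
\]
and the proposition follows if $C_0$ is large enough.
\end{proof}

\subsection{Crossings of long geodesics}

Let $D$ be a geodesic disc of small fixed radius, and let $D'$ be the concentric disc of half the radius. A \emph{chord} is a maximal geodesic segment in $D$ which meets $D'$. Chords carry the Hausdorff distance. If $\nu$ is a measure on chords and $B\subset D$, then $\nu[B]$ is the mass of the chords which meet $B$. The following lemma is proved in Appendix \ref{app}.

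\begin{lem}\label{lem:overlap}
For $a,a'\in(0,1)$ there is $\delta_0=\delta_0(a,a')>0$ such that the following holds for small $r$. Let $\nu_1,\nu_2$ be probability measures on chords. Suppose that each chord in the support of $\nu_1$ meets each chord in the support of $\nu_2$ in a single point, which lies in $D'$. Call these the crossing points. Suppose also that, for $i=1,2$,
\begin{enumerate}
\item each ball of chords of radius $s\ge r$ has $\nu_i$-mass at most $r^{-\delta_0}s$;
\item $\nu_i[B(x,r^a)]\le r^{a'}$ for each crossing point $x$.
\end{enumerate}
Then there is an $r$-separated set of at least $r^{3a-2}$ crossing points $x$ with $\nu_i[B(x,r)]\ge r^{1+2a}$ for $i=1,2$.
\end{lem}

The second hypothesis excludes two pencils with a common vertex, which meet nowhere else. To produce crossings we use the argument by which Birman and Series \cite{BS} showed that simple geodesics are sparse.

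\begin{lem}\label{lem:simple}
Let $(M,g)$ be negatively curved. There is $C_2$ such that the following holds for large $T$.
\begin{enumerate}
\item\label{it:classes} The simple geodesic segments of length at most $2T$ fall into at most $T^{C_2}$ classes. Any two segments of one class have lifts to the universal cover whose initial points, and whose terminal points, are within distance $C_2$.
\item\label{it:tangent} Consider the vectors whose geodesic has a self-intersection at times in $[-T,T]$ which is not $e^{-C_2T}$-transversal. For some $C$, they are covered by $e^{CT}$ tubes of radius $e^{-(C+1)T}$.
\end{enumerate}
\end{lem}

\begin{proof}
Triangulate $M$ by small geodesic triangles. After a small perturbation, a simple segment is still simple, misses the vertices and is transversal to the edges. It crosses edges $O(T)$ times. Discard its two end pieces, so that it starts and ends on edges. Inside each triangle it now consists of disjoint arcs which cut off corners. Record the number of arcs at each corner of each triangle. For each endpoint record its edge, its rank along that edge and the adjacent triangle that the segment uses. By disjointness, these data determine the sequence of edges that are crossed. There are at most $T^C$ possible records, which proves \eqref{it:classes}.

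For \eqref{it:tangent}, let $\theta=e^{-C_2T}$. Suppose that $\varphi_tz$ and $\varphi_{t'}z$ have the same base point, and that $\varphi_{t'}z$ is within $\theta$ of $\pm\varphi_tz$. With the minus sign, the vector at time $(t+t')/2$ would be within $\theta e^{CT}$ of its own negative, which is impossible for large $C_2$. With the plus sign, Anosov's closing lemma puts $z$ within $\theta e^{CT}$ of a periodic orbit of period at most $2T+1$. These orbits have total length at most $e^{CT}$. It remains to take $C_2$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
Let $a=\gamma/4$ and $\rho=r^a$. We will choose a small $\zeta>0$, and then a much smaller $\delta=\delta(\gamma)$. We use the following standard property of the universal cover, valid with some $c\in(0,1)$. If a geodesic is at bounded distances $d_-,d_+$ from another geodesic at times $t_-<t_+$, then at an intermediate time $t$ its distance from it is
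\begin{equation}\label{eq:convex}
\lesssim d_-e^{-c(t-t_-)}+d_+e^{-c(t_+-t)} .
\end{equation}
Define $T_1\le T_2$ by $e^{-cT_1}=r^{3\delta}$ and $e^{-cT_2}=\rho^{3\zeta}$. We say that $z$ \emph{visits} a set at time $t$ if $\pi\varphi_tz$ belongs to it.

\smallskip
\emph{Case 1: each ball of radius $\rho$ is visited during $|t|\le T_1+1$ by vectors of total $\nu$-mass at most $\rho^\zeta$.}
Put $T=T_1$, $I=[-T,T]$ and $Z=SM$. By Lemma \ref{lem:simple},\eqref{it:classes} and \eqref{eq:convex}, the vectors whose geodesic is simple on $I$ are covered by $T^C$ tubes of radius $Ce^{-cT}$. Their mass is at most $r^{2\delta}$.

\smallskip
\emph{Case 2: some ball $B$ of radius $\rho$ is visited by more mass.}
After reversing time if necessary, the set $Z$ of vectors which visit $B$ during $[0,T_1+1]$ has mass at least $\rho^\zeta/2$. Put $T=T_2$ and $I=[-T,-2]$.

Suppose that the geodesic of $z\in Z$ is simple on $I$. Once its class is given, there are at most $e^{CT_1}$ choices for the lift of $B$ which it visits. By \eqref{eq:convex}, all such $z$ are covered by $e^{CT_1}T^C$ tubes of radius $C(\rho+e^{-cT})$. Their mass is at most $\rho^{2\zeta}$ if $\delta$ is small.

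Now let $B'$ be any ball of radius $\rho$. A lift of $B$ and a lift of $B'$ which are visited at least unit time apart determine the segment between them up to $C\rho$. So the vectors of $Z$ which visit $B'$ during $[-T-1,-1]$ have mass at most $e^{CT}\rho$.

\smallskip
In both cases $\nu(Z)\ge e^{-T/2}$, and only a small fraction of $Z$ is simple on $I$. Let $\theta=e^{-C_2T}$. By Lemma \ref{lem:simple},\eqref{it:tangent}, half of the mass of $Z$ consists of vectors whose geodesic has a $\theta$-transversal self-intersection at times in $I$. Cover these vectors by balls of radius $e^{-CT}$, so small that their images under $\varphi_t$, $|t|\le T$, have diameter at most $\theta^3$. One of the balls contains a set $Z'$ of these vectors with $\nu(Z')\ge e^{-C'T}$.

Pick $z_0\in Z'$, and let its geodesic cross itself $\theta$-transversally at the point $x_0$, at the times $t_1,t_2\in I$. Let $\nu_i$ be the image of $\nu|_{Z'}$ under $\varphi_{t_i}$. We normalize it and regard it as a measure on the chords of a disc centered at $x_0$. Every chord of $\nu_1$ crosses every chord of $\nu_2$ within distance $C\theta^2$ of $x_0$. A ball of chords of radius $s\ge r$ has $\nu_i$-mass at most $e^{CT}s$. Moreover, $\nu_i[B(x,\rho)]$ is at most $e^{CT_1}\rho^\zeta$ in Case 1 and at most $e^{CT_2}\rho$ in Case 2.

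Choose $\zeta$ so small that $e^{CT_2}\le\min(\rho^{-1/2},r^{-\delta_0(a,a/2)})$. Then choose $\delta$ so small that $e^{CT_1}\le\min(\rho^{-\zeta/2},r^{-\delta_0(a,a\zeta/2)})$. Lemma \ref{lem:overlap} now applies in both cases. It gives at least $r^{3a-2}$ points $x$, which are $r$-separated, with $\nu_i[B(x,r)]\ge r^{1+2a}$.

Let $\xi_i$ be the parallel translate of $\varphi_{t_i}z_0$ to such a point $x$. A chord of $\nu_i$ which meets $B(x,r)$ spends time at least $r$ in $S(\xi_i)$. Hence $\bar\nu(S(\xi_i))\ge e^{-C'T}r^{2+2a}\ge r^{2+\gamma}$. For small $\zeta$ we also have $T+1\le\gamma\log(1/r)$ and $\theta\ge r^\gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}, part \eqref{it:generic}}\label{sec:generic}

Fix a negatively curved metric $g$, a number $\eps\in(0,1)$ and an integer $m\ge2$. For large $\Lambda$ we perturb $g$ by truncated white noise:
\[
\tilde g=(1+\tau W)g,\qquad W=\sum_{\lambda_j\le\Lambda^2}\mathsf g_jf_j,\qquad\tau=\Lambda^{-m-20},
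\]
where the $\mathsf g_j$ are independent standard Gaussians. We will show that, with high probability, every eigenfunction of $\tilde g$ with eigenvalue in $[\Lambda^\eps,\Lambda]$ falls under case \eqref{it:b} of Proposition \ref{prop:dichotomy}. All operators below refer to the fixed metric $g$.

Let $\mathcal K$ be the set of $k\in\tau^2\mathbb Z$ with $\frac12\Lambda^{\eps/2}\le k\le2\Lambda^{1/2}$. For $k\in\mathcal K$ put
\[
h=1/k,\qquad\Pi=\mathbf 1_{[k-1,k+1]}(Q),\qquad\sigma=\tau k^{3/2}\log\Lambda .
\]
Then $h^A\le\sigma\le1$ with $A=3(m+20)/\eps$. Let $\delta$ and $\kappa$ be given by Proposition \ref{prop:dichotomy} for $A$ and $\eps/2$. We recall three standard estimates. The first is the local Weyl law in negative curvature \cite{Bd}, the second is in \cite{So2}, and the third is in \cite[Chapter 5]{So1}:
\begin{equation}\label{eq:standard}
\Pi(x,x)\asymp k,\qquad\int_{B(x,s)}|\Pi v|^2\lesssim s\|v\|_2^2,\qquad|\chi_0(Q-k)(x,y)|^2\lesssim\frac k{h+d(x,y)} .
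\end{equation}
Here $s\ge h$, and $\chi_0\ge\mathbf 1_{[-1,1]}$ is a Schwartz function whose Fourier transform has small support.

Call a union $E$ of at most $h^\delta w^{-2}$ tubes from $\mathcal T$ a \emph{sparse set}. There are at most $\exp(Ckh^{2\kappa})$ sparse sets.

\begin{lem}\label{lem:sparse}
For each sparse set $E$ there is a subspace $V_E\subset\Ran\Pi$, of dimension at most $kh^{\delta/3}$, with the following property. If $u$ satisfies \eqref{eq:quasi} and $\mu(SM\setminus E)\le\sigma^2h^\delta$, then
\[
\dist(\Pi u,V_E)\lesssim h^{\delta/4},\qquad\dist\big(\Pi(U(1)-1)u,V_E\big)\lesssim\sigma h^{\delta/4}.
\]
\end{lem}

\begin{proof}
Let the symbol $a$ equal one on the $Cw$-neighborhood of $E\cup\varphi_1E\cup\varphi_{-1}E$ and be supported in the $2Cw$-neighborhood. The operator $\Op(\chi_z)$ is localized over a ball of radius $Cw$, and its squared Hilbert--Schmidt norm is $O(w^4/h^2)$. So \eqref{eq:standard} gives $\|\Op(\chi_z)\Pi\|_{HS}^2\lesssim w^5/h^2$. We apply \eqref{eq:onshell} and Lemma \ref{lem:micro},\eqref{it:upper} to an orthonormal basis of $\Ran\Pi$ and obtain
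\[
\|\Pi\Op(a)\|_{HS}^2\lesssim h^\delta w^{-3}\cdot w^5h^{-2}=kh^{\delta-2\kappa}.
\]
Let $V_E$ be spanned by the left singular vectors of $\Pi\Op(a)$ with singular values above $h^{\delta/4}$. Its dimension is at most $kh^{\delta/3}$. For every $v$ with $\|v\|_2\lesssim1$,
\[
\dist(\Pi v,V_E)\le h^{\delta/4}\|v\|_2+\|\Op(\psi_w)(1-\Op(a))v\|_2+O(h^\infty).
\]
For $v=u$ and for $v=U(1)u$ the middle term is $\lesssim\sigma h^{\delta/2}$, by Egorov's theorem and Lemma \ref{lem:micro},\eqref{it:upper}. The same then holds for $v=(U(1)-1)u$, whose norm is $\lesssim\sigma$ by \eqref{eq:shell}.
\end{proof}

On $\Ran\Pi$ the operator
\[
B=\frac k{Q+k}\cdot\frac{e^{i(Q-k)}-1}{Q-k}
\]
and its inverse are uniformly bounded. Let $\widehat V_E$ be the real span of the real and imaginary parts of the functions in $V_E+B^{-1}V_E$. This space does not depend on $W$, and its dimension is at most $4kh^{\delta/3}$. The next lemma says that the noise moves every vector of $\widehat V_E$ away from $\widehat V_E$. Its proof is the union bound used for compressible vectors in random matrix theory, as in \cite{RV}.

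\begin{lem}\label{lem:noise}
With probability tending to one as $\Lambda\to\infty$, the following hold for all $k\in\mathcal K$.
\begin{enumerate}
\item\label{it:small} $\|W\|_{C^l}\le\Lambda^{l+3}$ for $0\le l\le m$.
\item\label{it:norm} $\|\Pi_nW\Pi\|^2\lesssim(n+k)\log\Lambda$ for all $n\ge0$.
\item\label{it:spread} $\dist(\Pi Wv,\widehat V_E)^2\gtrsim k/\log k$ for every sparse set $E$ and every unit vector $v\in\widehat V_E$.
\end{enumerate}
\end{lem}

\begin{proof}
Part \eqref{it:small} follows from $\|W\|_2\lesssim\Lambda$ and the Sobolev inequality. It implies part \eqref{it:norm} for $n\ge\Lambda^6$. For the other $n$ write $\Pi_nW\Pi=\sum\mathsf g_jA_j$, where $A_j=\Pi_nf_j\Pi$. Bessel's inequality gives
\[
\Big\|\sum A_jA_j^*\Big\|\le\sup_x\Pi(x,x)\lesssim k,\qquad\Big\|\sum A_j^*A_j\Big\|\le\sup_x\Pi_n(x,x)\lesssim n+1 .
\]
By the tail bound for Gaussian matrix series \cite{Tr}, the probability that $\|\sum\mathsf g_jA_j\|\ge t$ is at most $C(n+k)\exp(-ct^2/(n+k))$. There are polynomially many pairs $(n,k)$, so \eqref{it:norm} follows.

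For \eqref{it:spread}, first fix $k$, $E$ and $v$. The vector $\Pi Wv$ is a centered real Gaussian vector with covariance $\Gamma+O(\Lambda^{-\infty})$, where $\Gamma=\Pi v^2\Pi$. Indeed, a product of two functions from $\Ran\Pi$ has a negligible component at frequencies above $\Lambda$, as $k\le2\sqrt\Lambda$. By \eqref{eq:standard},
\[
\tr\Gamma\asymp k,\qquad\tr\Gamma^2\le\iint v(x)^2v(y)^2|\chi_0(Q-k)(x,y)|^2\ud x\ud y\lesssim k\log k .
\]
Since $\dim\Ran\Pi\lesssim k$, the eigenvalues of $\Gamma$ above a small constant $c$ carry half of its trace. By the Cauchy--Schwarz inequality there are $\gtrsim k/\log k$ of them. By interlacing, this remains true after compression to the orthogonal complement of $\widehat V_E$. The lower tail of the chi-squared distribution now gives
\[
\mathbb P\big(\dist(\Pi Wv,\widehat V_E)^2\le c'k/\log k\big)\le\exp(-c'k/\log k).
\]
The unit sphere of $\widehat V_E$ has an $h$-net with at most $\exp(Ckh^{\delta/3}\log k)$ points. We take a union bound over these points, the sparse sets and $k\in\mathcal K$. Part \eqref{it:norm} lets us pass from the net to the whole sphere.
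\end{proof}

\begin{prop}\label{prop:perturb}
If $W$ is as in Lemma \ref{lem:noise} and $\Lambda$ is large, then every eigenfunction of $\tilde g$ with eigenvalue $\lambda\in[\Lambda^\eps,\Lambda]$ is $\eps$-oscillating.
\end{prop}

\begin{proof}
Let $u$ be such an eigenfunction, normalized in $L^2(M,g)$, so that $Q^2u=\lambda(1+\tau W)u$. Let $k\in\mathcal K$ be nearest to $\sqrt\lambda$. Then $(h^2\Delta+q)u=0$ with $|q-1|\le h$. Also $\|u-\Pi u\|_2\le\|(Q-k)u\|_2\lesssim\tau\Lambda^4$. Substituting this back into the equation gives, in $L^2$,
\begin{equation}\label{eq:born}
(Q-k)u=\tau k^2(Q+k)^{-1}W\Pi u+O(\tau^2\Lambda^8).
\end{equation}
Together with Lemma \ref{lem:noise},\eqref{it:norm}, this proves \eqref{eq:quasi}.

Suppose that $\mu(SM\setminus E)<\sigma^2h^\delta$ for a sparse set $E$. By \eqref{eq:born},
\[
\Pi(U(1)-1)u=\tau kB\,\Pi W\Pi u+O(\tau^2\Lambda^8).
\]
Lemma \ref{lem:sparse} then shows that the real function $\Pi W\Pi u$ is within $C\sqrt k\,h^{\delta/4}\log\Lambda$ of $\widehat V_E$. It also shows that $\Pi u$ is within $Ch^{\delta/4}$ of a unit vector $v\in\widehat V_E$. Using Lemma \ref{lem:noise},\eqref{it:norm} once more, we get
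\[
\dist(\Pi Wv,\widehat V_E)\lesssim\sqrt k\,h^{\delta/4}\log\Lambda,
\]
which contradicts Lemma \ref{lem:noise},\eqref{it:spread}.

So case \eqref{it:b} of Proposition \ref{prop:dichotomy} holds, and $u$ is $\eps/2$-oscillating with respect to $g$ and $h$. Passing to $\tilde g$ and $\lambda^{-1/2}$ changes $H$ by $O(hH)$ and $h\nabla P$ by $O(hH^2)$. After doubling $L$, we find that $u$ is $\eps$-oscillating with respect to these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main},\eqref{it:generic}]
Let $\mathcal U_\eps$ be the set of negatively curved metrics for which there is $\Lambda$, with $\Lambda^\eps>1/\eps$, such that all eigenfunctions with eigenvalue in $[\Lambda^\eps,\Lambda]$ are $\eps$-oscillating. This set is dense by Proposition \ref{prop:perturb}, because $m$ is arbitrary and $\tilde g\to g$ in $C^m$ as $\Lambda\to\infty$.

It is also open. Indeed, let $g_i\to g\in\mathcal U_\eps$, and take normalized eigenfunctions of $g_i$ with eigenvalues in $[\Lambda^\eps,\Lambda]$. A subsequence converges in $C^2$ to an eigenfunction of $g$ with eigenvalue in the same closed interval. Being $\eps$-oscillating is an open condition, by Fatou's lemma.

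Intersect the sets $\mathcal U_{1/n}$, $n\ge2$, with the residual set of metrics whose non-constant eigenfunctions are Morse \cite{Uh}. For a metric in the intersection, Proposition \ref{prop:count} and \eqref{eq:count} give the required bound once $n$ is large in terms of $\eps$. The statement on upper density follows from Weyl's law.
\end{proof}

\section{Proof of Theorem \ref{thm:main}, part \eqref{it:modular}}\label{sec:modular}

Let $f$ be a real Hecke--Maass cusp form with $\|f\|_2=1$, and let $h=\lambda^{-1/2}$. We use two arithmetic theorems. The microlocal lifts of these forms converge to the Liouville measure, by Lindenstrauss \cite{Li} and Soundararajan \cite{Sou}. Their $L^4$ norms satisfy $\|f\|_4\le\lambda^{o(1)}$, by Ki \cite{Ki}.

\begin{proof}[Proof of Theorem \ref{thm:main},\eqref{it:modular}]
We may assume that $D$ is a small hyperbolic disc. Embed a slightly larger disc isometrically in a closed hyperbolic surface $M$. Multiply $f$ by a cutoff which equals one near $\overline D$, and normalize. The resulting function $u$ on $M$ satisfies \eqref{eq:quasi} with a constant $\sigma$, and it solves $(h^2\Delta+1)u=0$ near $\overline D$.

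Let $\eta=\min(\eps,1/2)/C_0$, $a=\eta/2$ and $\kappa=\eta/10$. Put $r=wh^{-\kappa}$, $R=rh^{-2\kappa}$ and $\rho=r^a$. Choose $1/4=\zeta_1>\zeta_2>\dots>\zeta_8$ with $\zeta_{i+1}\le\delta_0(a,a\zeta_i/2)/2$, and let $\delta=a\zeta_8/10$.

Apply Lemma \ref{lem:split} with $\alpha=h^{-\delta}$. The set $N_{Cw}\pi Z_\alpha$ has area $\lesssim h^\delta$. So Lemma \ref{lem:micro},\eqref{it:lower} and the $L^4$ bound give $\mu(Z_\alpha)\le h^{\delta/2-o(1)}$. Let $\mu'$ be the restriction of $\mu$ to the complement of $Z_\alpha$. It gives mass at most $h^{-\delta}s$ to each tube of radius $s\ge w$. By equidistribution and Lemma \ref{lem:micro},\eqref{it:upper}, it gives mass $\gtrsim1$ to each fixed non-empty open set of vectors over $D$.

Draw two triples of chords, which cross in nine distinct points of $D'$ at angles between a fixed $2\theta$ and $\pi-2\theta$. Restrict $\mu'$ to a small fixed neighborhood of a tangent vector to each chord. This gives six measures $\nu^{(1)},\dots,\nu^{(6)}$ on chords, which cross in nine well separated regions. Define $e_l$ by $\max_x\nu^{(l)}[B(x,\rho)]=\rho^{e_l}$. One of the seven intervals $(\zeta_{i+1},\zeta_i]$ contains none of the numbers $e_l$.

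If $e_l>\zeta_i$ we leave $\nu^{(l)}$ as it is. If $e_l\le\zeta_{i+1}$ we keep only the chords through a ball $B(x_l,\rho)$ which attains the maximum. Any ball of radius $\rho$ at a fixed distance from $x_l$ is then met by mass $\lesssim h^{-\delta}\rho$. At least three of the nine regions are at a fixed distance from all the points $x_l$. The two measures which cross in such a region satisfy, after normalization, the hypotheses of Lemma \ref{lem:overlap} with $a'=a\zeta_i/2$.

We obtain $r^{3a-2}$ points which are $r$-separated. The $r$-ball about each is met by $\mu'$-mass at least $r^{1+3a}$ from both families. We integrate along the chords and use Lemma \ref{lem:micro},\eqref{it:local}, and find that these points are $cr^{3a}$-broad. Proposition \ref{prop:broad} now applies with $\alpha$ a large constant, for which \eqref{eq:nostrong} is automatic. Hence $f$ is $C_0\eta$-oscillating on a fixed compact subset $Y$ of $D$.

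We may assume that $f$ has finitely many critical points in $D$. Let $N$ of them have positive index. Choose a cutoff $0\le\phi\le1$ which equals one on $Y$, is supported in a fixed compact subset $Y'$ of $D$, is constant near each critical point and has $|\nabla\phi|\lesssim1$. We use \eqref{eq:index} with $\psi=\phi F(P)$, and $F$ as in the proof of Proposition \ref{prop:count}. This gives
\begin{equation}\label{eq:localcount}
2\pi N\ge2h^{C_0\eta-2}-C-C\int_{Y'}|V| .
\end{equation}
Here $|V|\lesssim1+|\nabla\vartheta|$, where $\vartheta$ is the angle of $\nabla f$ in the coordinates of the upper half plane. The level sets of $\vartheta$ lie in the zero sets of the derivatives $\partial_ef$, with $e$ a constant unit vector.

These derivatives extend holomorphically to a fixed complex neighborhood of $\overline D$, where they are bounded by $e^{C/h}$. By equidistribution their suprema on $D'$ are $\gtrsim1$, uniformly in $e$. The estimate of Donnelly and Fefferman for analytic functions \cite[Sections 6 and 7]{DF} then bounds the length of their zero sets in $Y'$ by $C/h$. By the coarea formula, the integral in \eqref{eq:localcount} is $O(1/h)$. Since $C_0\eta=\min(\eps,1/2)$, we get $N\ge\lambda^{1-\eps}$ for large $\lambda$.
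\end{proof}

\appendix

\section{The overlap of two families of chords}\label{app}

Lemma \ref{lem:overlap} is close in spirit to the continuum Beck theorem of Orponen, Shmerkin and Wang \cite{OSW}. We derive it from the two-ends Furstenberg inequality of Wang and Wu, which rests on the work of Ren and Wang \cite{RW}. A version for curves appears in \cite{OWY}. We need only the one for lines, as geodesics can be straightened in small balls.

\begin{thm}[{\cite[Theorem 2.1]{WW1}, and \cite[Theorem 1.5]{WW2} with $t=1$}]\label{thm:WW}
Let $0<\eps_2<\eps_1<1$ and $\eps>0$. Let $\mathcal L$ be a $\varrho$-separated set of lines meeting the unit disc, with $O(s/\varrho)$ lines in each ball of lines of radius $s\ge\varrho$. For $\ell\in\mathcal L$ let $Y(\ell)$ be a union of $\varrho$-discs along $\ell$ in the unit disc. Assume that $|Y(\ell)|\ge p\varrho$, and that each disc of radius $\varrho^{\eps_1}$ contains at most a fraction $\varrho^{\eps_2}$ of $Y(\ell)$. Then
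\[
\Big|\bigcup_{\ell}Y(\ell)\Big|\gtrsim\varrho^{\eps+\eps_1/2}\,p^{1/2}\sum_\ell|Y(\ell)| .
\]
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
If the lemma fails, there is a sequence of counterexamples with $r\to0$ and $\delta_0\to0$. We show that the conclusion holds along a subsequence. Let $\nu=\nu_1+\nu_2$, and let $\varpi$ be the distribution of the crossing point under $\nu_1\times\nu_2$. Put $X_s(x)=\nu[B(x,s)]/s$. Then
\begin{equation}\label{eq:product}
\varpi(B(x,s))\le\nu_1[B(x,s)]\,\nu_2[B(x,s)]\le s^2X_s(x)^2 .
\end{equation}
The $s$-neighborhoods of two chords at distance $t$ meet in area $\lesssim s^2/(s+t)$. As in C\'ordoba's argument \cite{Co}, the first hypothesis therefore gives
\begin{equation}\label{eq:cordoba}
\int X_s^2\le r^{-o(1)}\qquad\text{for }s\ge r .
\end{equation}

\smallskip
\emph{Step 1: the growth of the density.}
By \eqref{eq:product}, the set $\{X_s\le r\}$ has $\varpi$-mass $O(r^2)$. We pigeonhole over finer and finer finite sets of exponents and pass to a diagonal subsequence. This gives a set $E$ of crossing points with $\varpi(E)\ge r^{o(1)}$, and a function $\mathsf d$, such that
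\begin{equation}\label{eq:exponent}
X_{r^b}=r^{-\mathsf d(b)+o(1)}\qquad\text{uniformly on }E
\end{equation}
for each rational $b\in(0,1]$. The function $\mathsf n(b)=b-\mathsf d(b)$ is non-negative and non-decreasing, since $\nu[B(x,r^b)]=r^{\mathsf n(b)+o(1)}$ on $E$. From \eqref{eq:product} and \eqref{eq:cordoba} we get
\[
r^{2\mathsf d(b)+o(1)}\le|N_{r^b}E|\le r^{2\mathsf d(b)-o(1)} .
\]
So $\mathsf d$ is non-negative and non-decreasing as well. Both functions thus extend to Lipschitz functions on $[0,1]$ which vanish at $0$, and \eqref{eq:exponent} holds for all $b\in(0,1]$.

Call $b\in(0,1)$ \emph{free} if $\mathsf n(b')>\mathsf n(b)$ for all $b'>b$. The second hypothesis gives $\mathsf n(a)\ge a'$. So the largest $b_0$ with $\mathsf n(b_0)=a'/2$ is free, and $0<b_0<a$.

\smallskip
\emph{Step 2: if $b$ is free and $b''=\min(2b,1)$, then $\mathsf d(b'')=\mathsf d(b)$.}
Put $R=r^b$, $s=r^{b''}$, $\varrho=s/R$ and $G=r^{\mathsf d(b)-\mathsf d(b'')}$. Cover $E$ by boundedly overlapping $R$-balls $B$ centered in $E$. Let
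\[
J_B=\sum_t\int_{2B}X_t^2,
\]
where $t$ runs over the dyadic numbers in $[s,CR]$. By \eqref{eq:cordoba}, $\sum_BJ_B\le r^{-o(1)}$. So some ball satisfies $\varpi(E\cap B)\ge r^{o(1)}J_B$. With $m=\nu[B]$ we also have $\varpi(E\cap B)\le m^2\lesssim J_B$. Hence
\begin{equation}\label{eq:goodball}
J_B\le r^{-o(1)}m^2,\qquad\varpi(E\cap B)\ge r^{o(1)}m^2 .
\end{equation}

Rescale $B$ to unit size. Each chord through $B$ is then within $O(R)$ of a line, and $R\le\varrho$ because $b''\le2b$. Let $\tilde\nu,\tilde\nu_1,\tilde\nu_2$ be the restrictions of our measures to these chords, divided by $m$. Two lines at distance $y$ contribute $\gtrsim1/(y+\varrho)$ to the term of $J_B$ with $t\asymp R(y+\varrho)$. So by \eqref{eq:goodball},
\[
\iint\frac{\ud\tilde\nu(\ell)\ud\tilde\nu(\ell')}{\dist(\ell,\ell')+\varrho}\le r^{-o(1)} .
\]
By \eqref{eq:goodball} again, lines $\ell$ of total $\tilde\nu_1$-mass $r^{o(1)}$ are each crossed inside $E\cap B$ by $\tilde\nu_2$-mass $r^{o(1)}$. By Markov's inequality we may also assume that the inner integral above is at most $r^{-o(1)}$ for each of them. These lines then have mass at most $r^{-o(1)}y$ in each ball of radius $y\ge\varrho$. Among them choose a maximal set $\mathcal L$ with the spacing required in Theorem \ref{thm:WW}. The covering argument of Lemma \ref{lem:split} shows that $\#\mathcal L\ge r^{o(1)}/\varrho$.

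Partition the rescaled set $E\cap B$ into cells of radius $\varrho$ about the points of a maximal $\varrho$-separated subset. For $\ell\in\mathcal L$, give each cell the $\tilde\nu_2$-mass of the chords which cross $\ell$ in it. Keep a dyadic class of cells with comparable masses and total mass $r^{o(1)}$. Let $Y(\ell)$ be the union of the $\varrho$-discs about their centers. These discs lie within $O(\varrho)$ of $\ell$, and the constant factor is harmless.

By \eqref{eq:exponent}, each cell has mass at most $r^{\mathsf n(b'')-\mathsf n(b)-o(1)}=r^{-o(1)}\varrho G$. So $|Y(\ell)|\ge p\varrho$ with $p=r^{o(1)}/G$. Now fix $\eps_1\in(0,1)$ and let $b'=b+\eps_1(b''-b)$. A disc of radius $\varrho^{\eps_1}$ carries mass at most $r^{\mathsf n(b')-\mathsf n(b)-o(1)}$. As $b$ is free, the two-ends hypothesis of Theorem \ref{thm:WW} holds with some $\eps_2>0$. Therefore
\[
\Big|\bigcup Y(\ell)\Big|\ge r^{o(1)}\varrho^{\eps_1/2}G^{-3/2}.
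\]
On the other hand, $X_{Cs}\ge r^{o(1)}Gm/R$ on the preimage of this union under the rescaling. So \eqref{eq:goodball} bounds the area of the union by $r^{-o(1)}G^{-2}$. It follows that $G\le\varrho^{-\eps_1}r^{-o(1)}$. Since $\eps_1$ is arbitrary, $\mathsf d(b'')=\mathsf d(b)$.

\smallskip
\emph{Step 3: conclusion.}
If $b$ is free and $2b<1$, then Step 2 shows that $\mathsf n$ has slope one on $[b,2b]$. So $3b/2$ is free. Starting from $b_0$, finitely many steps give $\mathsf d(1)=\mathsf d(b_0)\le a$. Thus $\nu[B(x,r)]\le r^{1-a-o(1)}$ on $E$.

Cover $E$ by the $r$-balls about the points of a maximal $r$-separated subset. By \eqref{eq:product}, the balls with $\min_i\nu_i[B(x,r)]<r^{1+2a}$ have total $\varpi$-mass at most $r^{a-o(1)}$. The other balls therefore carry mass $r^{o(1)}$, and each of them carries at most $r^{2-2a-o(1)}$. Their number is at least $r^{2a-2+o(1)}\ge r^{3a-2}$, as required.
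\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABBE} L. Alon, R. Band, M. Bersudsky and S. Egger, \emph{Neumann domains on graphs and manifolds}, arXiv:1805.07612.
\bibitem{BET} R. Band, S. K. Egger and A. J. Taylor, \emph{The spectral position of Neumann domains on the torus}, arXiv:1707.03488.
\bibitem{BF} R. Band and D. Fajman, \emph{Topological properties of Neumann domains}, Ann. Henri Poincar\'e 17 (2016).
\bibitem{Bd} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).
\bibitem{Be} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).
\bibitem{BS} J. S. Birman and C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).
\bibitem{BlS} M. D. Blair and C. D. Sogge, \emph{Refined and microlocal Kakeya--Nikodym bounds for eigenfunctions in two dimensions}, Anal. PDE 8 (2015).
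\bibitem{BLS} L. Buhovsky, A. Logunov and M. Sodin, \emph{Eigenfunctions with infinitely many isolated critical points}, Int. Math. Res. Not. (2020).
\bibitem{CMW} V. Cammarota, D. Marinucci and I. Wigman, \emph{On the distribution of the critical values of random spherical harmonics}, J. Geom. Anal. 26 (2016).
\bibitem{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).
\bibitem{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988).
\bibitem{DG} S. Dyatlov and C. Guillarmou, \emph{Microlocal limits of plane waves and Eisenstein functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem{GWX} C. Gao, S. Wu and Y. Xi, \emph{Sharp microlocal Kakeya--Nikodym estimates for eigenfunctions with applications}, arXiv:2509.01116.
\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
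\bibitem{GY} P. Gu and S.-T. Yau, \emph{Many critical points for eigenfunctions on closed surfaces}, arXiv:2612.03571.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{ILX} A. Iosevich, B. Liu and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. 144 (2022).
\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem{JN} D. Jakobson and N. Nadirashvili, \emph{Eigenfunctions with few critical points}, J. Differential Geom. 53 (1999).
\bibitem{JJ} S. U. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).
\bibitem{JZ} J. Jung and S. Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom. 102 (2016).
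\bibitem{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.
\bibitem{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem{OWY} W. O'Regan, S. Wu and G. Yi, \emph{Two-ends Furstenberg inequality for transversal families and applications to Fourier decay}, arXiv:2607.08461.
\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. 34 (2024).
\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.
\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008).
\bibitem{So1} C. D. Sogge, \emph{Fourier integrals in classical analysis}, 2nd ed., Cambridge University Press, 2017.
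\bibitem{So2} C. D. Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016).
\bibitem{Sou} K. Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).
\bibitem{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).
\bibitem{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976).
\bibitem{WW1} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.
\bibitem{WW2} H. Wang and S. Wu, \emph{Two-ends Furstenberg estimates in the plane}, arXiv:2509.21869.
\bibitem{Ya} S.-T. Yau, \emph{Problem section}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982.
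\bibitem{Ze} S. Zelditch, \emph{Eigenfunctions and nodal sets}, Surv. Differ. Geom. 18 (2013).
\bibitem{Zn} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.
\bibitem{Zy} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).
\end{thebibliography}

\end{document}
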